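\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\def\co{\colon\thinspace}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Exotic orientable surface links in the four-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct infinitely many closed orientable surfaces in $S^4$ which are topologically isotopic and pairwise smoothly inequivalent. The surfaces are disconnected, and they differ from one another by Fintushel--Stern knot surgery on a torus in the complement. The proof uses the Seiberg--Witten invariants of finite branched covers, together with a method for removing the singular points of a branch surface while keeping it orientable.
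\end{abstract}

\section{Introduction}

A basic problem about surfaces in $4$--manifolds is to compare smooth and topological isotopy. Two smoothly embedded surfaces form an \emph{exotic pair} if they are topologically isotopic but not smoothly isotopic. Finashin, Kreck and Viro \cite{FKV} found nonorientable exotic pairs in $S^4$, and Miyazawa \cite{Miy} found exotic projective planes there. Orientable examples in other closed manifolds come from the rim surgery of Fintushel and Stern \cite{FS97} and its twisted version \cite{Kim,KR}. Juh\'asz, Miller and Zemke \cite{JMZ} and Hayden \cite{Hayden} gave orientable examples with nonempty boundary in the $4$--ball.

None of these constructions produces closed orientable examples in $S^4$, which leaves the following well-known question.

\begin{ques}\label{ques}
Is there an exotic pair of closed orientable surfaces in $S^4$?
\end{ques}

The method of \cite{FKV} is to tell surfaces apart by their branched covers. A cover of $S^4$ branched along an orientable surface has signature zero \cite{Viro}. Exotic $4$--manifolds of signature zero exist (see \cite{Bay} for recent small examples), but one must also present them as covers of the standard sphere, branched along orientable surfaces that are topologically isotopic. We do this, and answer Question~\ref{ques} for surface links.

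\begin{thm}\label{thm:Main}
There are smoothly embedded closed orientable surfaces $\Sigma_1,\Sigma_2,\dots$ in $S^4$ such that any two of them are related by a topological ambient isotopy, while the pairs $(S^4,\Sigma_i)$ are pairwise non-diffeomorphic.
\end{thm}

The surfaces $\Sigma_i$ are not connected. Question~\ref{ques} is often asked for connected surfaces, and we do not settle that version; see Remark~\ref{rem:conn}. To our knowledge, no closed orientable examples in $S^4$ were previously known, with any number of components.

Our strategy comes from the work of Ni \cite{Ni} on knot surgery in torus bundles. When the Seiberg--Witten invariant of a knot surgery manifold is too weak, Ni builds finite covers out of copies of its pieces, computes their invariants by gluing along essential tori, and compares the outcome with Taubes' theorem on symplectic manifolds. We apply this idea to a knot surgery in the complement of a surface $\Sigma\subset S^4$. The surgery torus is null-homologous, and the surgery changes neither the sphere nor the topological type of $\Sigma$. We choose $\Sigma$ so that some finite branched cover is symplectic and the torus has essential lifts to it. The gluing formula then detects the surgery.

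The new difficulty is the construction of this cover. Every closed oriented $4$--manifold covers $S^4$ with an embedded branch surface, by Piergallini \cite{Pier} and Iori--Piergallini \cite{IP}, but their surfaces are in general nonorientable. Like them, we cancel singular points in pairs with the help of extra sheets. Our cancellation preserves orientability, and it shows that the class of covers of $S^4$ with orientable branch surface is closed under suitable double branched covers. Two further ingredients are borrowed. Doubling a manifold along a surface in order to detect rim surgery goes back to \cite{FS97}. Using a topological compressing disk and Zeeman's theorem to undo a $1$--twist rim surgery is an idea of \cite{JMZ}.

Unless we say otherwise, manifolds are smooth and oriented, and surfaces may be disconnected. We write $\nu(M)$ for a closed tubular neighborhood of $M$ and $\nu^\circ(M)$ for the open one. We write $N_K$ for the exterior of a knot $K\subset S^3$ and $\Delta_K$ for its symmetrized Alexander polynomial.

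Section~\ref{sect:Rim} treats twisted rim surgery on two parallel sheets. Section~\ref{sect:SW} recalls what we need from Seiberg--Witten theory. In Section~\ref{sect:Sympl} we construct a symplectic manifold of signature zero, and in Section~\ref{sect:Cover} we develop the branched covers. These are combined in Section~\ref{sect:Proof} to prove Theorem~\ref{thm:Main}.

\section{Twisted rim surgery}\label{sect:Rim}

Let $T$ be a torus in a $4$--manifold with $\nu(T)\cong T^2\times D^2$. A \emph{knot surgery} on $T$ using $K$ replaces $\nu(T)$ with $S^1\times N_K$, by any orientation-compatible gluing that matches the longitude of $K$ with $\mathrm{pt}\times\partial D^2$.

Let $a\subset D^3$ be the vertical diameter and $R_\theta$ the rotation about it by the angle $\theta\in S^1$. Fix a rotation-invariant tube $\nu(a)$ and a straight arc $a^+\subset\nu^\circ(a)$ parallel to $a$. Put
\[A=S^1\times a,\qquad A^+=S^1\times a^+,\qquad \nu(A)=S^1\times\nu(a).\]
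The closure of $(S^1\times D^3)\setminus\nu(A)$ is a tubular neighborhood of the \emph{rim torus} $T=S^1\times\mu$, where $\mu$ is a circle around $\nu(a)$.

Given a knot $K$, let $a_K\subset D^3$ be an arc of knot type $K$ that agrees with $a$ near $\partial D^3$. Let $e_K\co\nu(a)\to\nu(a_K)$ be a zero-framed identification which is the identity near $\partial D^3$. Define
\[\epsilon_K\co\nu(A)\to S^1\times D^3,\qquad \epsilon_K(\theta,x)=(\theta,R_\theta e_KR_{-\theta}\,x),\]
and set $A_K=\epsilon_K(A)$ and $A_K^+=\epsilon_K(A^+)$. Replacing $A$ with $A_K$ is the \emph{$1$--twist rim surgery} of \cite{Kim}. The map $(\theta,x)\mapsto(\theta,R_\theta x)$ identifies $S^1\times N_K$ with the exterior of $A_K$. Hence:
\begin{equation}\label{eq:rim}
\parbox{0.84\textwidth}{a knot surgery on $T$ using $K$ turns $(S^1\times D^3,A\cup A^+)$ into a pair which is diffeomorphic rel boundary to $(S^1\times D^3,A_K\cup A_K^+)$.}
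\end{equation}

Choose a disk $E_0\subset\partial D^3$ disjoint from $\nu(a)$, and attach a $2$--handle to form the $4$--ball
\[Q=(S^1\times D^3)\cup(D^2\times E_0).\]

\begin{lem}\label{lem:Zeeman}
There is a diffeomorphism of $Q$, equal to the identity near $\partial Q$, which carries $A_K\cup A_K^+$ to $A\cup A^+$.
\end{lem}

\begin{proof}
Let $E_1$ be the closure of $\partial D^3\setminus E_0$, and let $P=D^2\times E_1$. Then $Q\cup P=S^4$, and the sphere $A_K\cup(D^2\times\partial a)$ is the $1$--twist spin of $K$. It is unknotted by Zeeman's theorem \cite{Zeeman}. So some diffeomorphism $\Psi$ of $S^4$ carries it to $O=A\cup(D^2\times\partial a)$, preserving the orientations of $S^4$ and of the $2$--spheres.

We first arrange that $\Psi$ is the identity near $P$, using the usual classification of $1$--handles on a surface (compare \cite{Boyle}). The pair $(P,D^2\times\partial a)$ shrinks into any neighborhood of an arc $c\subset\{0\}\times E_1$ joining the two disks. Thus the embedding $\Psi|_P$ of this pair in $(S^4,O)$ is determined up to isotopy by the arc $\Psi(c)$ and its normal framing.

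The group $\pi_1(S^4\setminus O)$ is generated by a meridian, which can be absorbed by turning one end of the arc around $O$. So $\Psi(c)$ is homotopic, hence isotopic, to $c$ through arcs meeting $O$ only at their ends. The two framings then differ by a path in $SO(3)$. By the choice of orientations, the ends of this path lie in the subgroup $SO(2)$ rotating the tangent plane of $O$, and they are free to move in it. Since $\pi_1SO(2)\to\pi_1SO(3)$ is onto, the path can be made constant. By isotopy extension we may assume that $\Psi$ is the identity near $P$. It now restricts to a diffeomorphism of $Q$ which carries $A_K$ to $A$ and is the identity near $\partial Q$.

It remains to deal with the parallel copy. Write $\nu(A)=A\times D^2$, with $A^+=A\times\{w_0\}$. By uniqueness of tubular neighborhoods we may assume
\[\Psi\epsilon_K(z,w)=(\psi(z),\lambda(z)w),\]
where $\psi$ is a diffeomorphism of $A$, $\lambda\co A\to S^1$ is a map, and both are trivial near $\partial A$. Let $j$ be the degree of $\lambda$ along $\{0\}\times a$.

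Close up $\{0\}\times a^+$ by an arc $b\subset\{0\}\times E_1$ to a loop having linking number zero with $A$. Because $e_K$ is zero-framed, the loop $\epsilon_K(\{0\}\times a^+)\cup b$ has linking number zero with $A_K$. Its image under $\Psi$ therefore has linking number zero with $A$. On the other hand, the core circle of $A^+$ is null-homotopic in $Q\setminus A$, thanks to the $2$--handle. So $\psi$ has no effect on this linking number, which equals $\pm j$. Hence $j=0$, and $\lambda$ is null-homotopic rel $\partial A$. After one more isotopy we have $\lambda=1$ and $\Psi(A_K^+)=A^+$.
\end{proof}

We will use a $2$--handle that is only topologically embedded. It is supplied by the following results.

\begin{thm}[Freedman {\cite[11.7B and 9.3]{FQ}}]\label{thm:Freedman}
If $\gamma\subset S^3$ is a knot with $\Delta_\gamma=1$, then a zero-framed parametrization $S^1\times D^2\to\nu(\gamma)$ extends to a topological embedding $D^2\times D^2\to D^4$ which meets $S^3$ exactly in $\nu(\gamma)$.
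\end{thm}

\begin{thm}[Rudolph]\label{thm:Rudolph}
(1) If $J$ is a nontrivial strongly quasipositive knot, then the standard genus one Seifert surface of the untwisted positive Whitehead double of $J$ is quasipositive \cite{R2,R3}.

(2) Every quasipositive surface is isotopic to a subsurface of the fiber surface of the torus link $T_{n,n}$ for some $n$ \cite{R1}.
\end{thm}

Let $J$ be the untwisted positive Whitehead double of the positive trefoil. It is nontrivial, it is strongly quasipositive by (1), and $\Delta_J=1$. Apply (1) to $J$ and then apply (2). We obtain an integer $n$, fixed from now on, and simple closed curves $\gamma,\gamma'$ on the fiber surface $F_0$ of $T_{n,n}$ with these properties: $\gamma$ has knot type $J$, the framing of $\gamma$ given by $F_0$ is zero, and $\gamma'$ crosses $\gamma$ exactly once.

Let $V\subset\mathbb R^4$ be the ball of radius $4$. In polar coordinates, let
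\[F=(F_0\times\{2\})\cup(\partial F_0\times[2,4])\]
be the pushed-in surface, with corners rounded. Trivialize $\nu(\gamma)\subset S^3$ using $F_0$. Then $\nu(\gamma)\times[1,3]$ is a copy of $S^1\times D^3$ which meets $F$ in $A$. Let $F^+$ be any nearby parallel copy of $F$ meeting $S^1\times D^3$ in $A^+$. Replacing $A\cup A^+$ with $A_K\cup A_K^+$ gives a surface $F_K\cup F_K^+\subset V$.

\begin{prop}\label{prop:Top}
For every $K$, there is a topological isotopy of $V$, fixed on $\partial V$, which carries $F_K\cup F_K^+$ to $F\cup F^+$.
\end{prop}

\begin{proof}
Apply Theorem~\ref{thm:Freedman} in the ball of radius $1$, which misses $F\cup F^+$. It extends the inclusion of $S^1\times D^3$ to a topological embedding of $Q$ in the interior of $V$, whose image meets $F\cup F^+$ in $A\cup A^+$. Transport the map of Lemma~\ref{lem:Zeeman} by this embedding and extend it by the identity. This gives a homeomorphism of $V$ with the required effect. It is isotopic to the identity rel $\partial V$ by the Alexander trick.
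\end{proof}

\section{Seiberg--Witten invariants and knot surgery}\label{sect:SW}

Let $X$ be a closed connected $4$--manifold with $b_2^+(X)>1$, and let $H(X)=H^2(X)/\mathrm{Tors}$. We collect the Seiberg--Witten invariants in the finite sum
\[\underline{SW}_X=\sum_{\mathfrak s\in\mathrm{Spin}^c(X)}sw_X(\mathfrak s)\,[c_1(\mathfrak s)]\in\mathbb Z[H(X)],\]
which is defined up to sign. Let $m(X)$ be the largest absolute value of a coefficient of $\underline{SW}_X$. This number is an invariant of the oriented diffeomorphism type of $X$.

\begin{thm}[Taubes \cite{T1,T2}]\label{thm:Taubes}
If $(X,\omega)$ is symplectic, then the canonical Spin$^c$ structure $\mathfrak k$ has $sw_X(\mathfrak k)=\pm1$. No other $\mathfrak s$ with $sw_X(\mathfrak s)\neq0$ satisfies $c_1(\mathfrak s)\cdot[\omega]=c_1(\mathfrak k)\cdot[\omega]$. In particular $\underline{SW}_X\ne0$.
\end{thm}

The next formula is due to Fintushel and Stern \cite{FS98}. In the generality stated here it follows from Taubes' gluing theorem along essential $3$--tori \cite{T3} and the Meng--Taubes theorem \cite{MT}; see \cite[Sections 3 and 4]{Ni}.

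\begin{thm}\label{thm:FS}
Let $T\subset X$ be a torus with $[T]^2=0$ and $[T]\ne0\in H_2(X;\mathbb R)$, and let $t=\mathrm{PD}[T]$. If $X_K$ is obtained by knot surgery on $T$ using $K$, then under the natural identification $H(X_K)\cong H(X)$ we have
\[\underline{SW}_{X_K}=\pm\,\underline{SW}_X\cdot\Delta_K(t^2).\]
\end{thm}

\begin{cor}\label{cor:Large}
Let $X$ be symplectic, and let $T_1,T_2$ be disjoint parallel copies of a torus $T$ as in Theorem~\ref{thm:FS}. Let $X'$ be obtained by knot surgery on both $T_1$ and $T_2$ using $K$. If $\Delta_K$ has leading coefficient $\ell$, then $m(X')\ge\ell^2$.
\end{cor}

\begin{proof}
Two applications of Theorem~\ref{thm:FS} give $\underline{SW}_{X'}=\pm\underline{SW}_X\cdot\Delta_K(t^2)^2$. Order the free abelian group $H(X)$ so that $t$ is positive. Leading coefficients then multiply, and $\underline{SW}_X\neq0$ by Theorem~\ref{thm:Taubes}.
\end{proof}

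\section{A symplectic manifold of signature zero}\label{sect:Sympl}

We will place the surface $F$ of Section~\ref{sect:Rim} in a symplectic surface of square zero, and then double the ambient manifold along that surface. To make the square zero we use the diagonal in a product of curves, much as in the Atiyah--Kodaira construction \cite{At}.

Let $C$ be a hyperelliptic curve of genus $g=(2n+1)^2$, with hyperelliptic map $\eta\co C\to\mathbb{CP}^1$. Choose the coordinate on $\mathbb{CP}^1$ so that $0$ and $1$ are not branch values. Give $N=C\times C$ a product K\"ahler form.

\begin{lem}\label{lem:B}
There are a connected symplectic surface $B\subset N$ with $[B]^2=0$ and a ball $V_0\subset N$ such that $(V_0,B\cap V_0)\cong(V,F)$.
\end{lem}

\begin{proof}
The map $\eta\times\eta$ is branched along finitely many horizontal and vertical lines in $\mathbb{CP}^1\times\mathbb{CP}^1$. Take a small round ball about $(0,1)$ which misses these lines and the diagonal. For small $\varepsilon\ne0$, the curve $x^n+(y-1)^n=\varepsilon$ has bidegree $(n,n)$ and meets the ball in the Milnor fiber of $x^n+y^n$. This is a pushed-in fiber surface of $T_{n,n}$ \cite{Milnor}. Perturb the curve slightly in its linear system so that it is smooth, is transverse to the branch lines and the diagonal, and avoids the points where two of these meet.

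Its preimage $B_0\subset N$ is smooth. It is ample, hence connected, and it meets the diagonal $\Gamma\subset N$ transversely. Its class is $2n(H_1+H_2)$, where $H_1,H_2$ are the classes of the two factors. Smoothing the positive double points of $B_0\cup\Gamma$ gives a connected symplectic surface $B$, and
\[[B]^2=[B_0]^2+2[B_0]\cdot[\Gamma]+[\Gamma]^2=8n^2+8n+2-2g=0.\]
Take $V_0$ to be a lift of the small ball.
\end{proof}

Identify $V_0$ with $V$. The curve $\gamma$ is non-separating in $B$, since $\gamma'$ crosses it once. So we can trivialize $\nu(B)=B\times D^2$ in a way that extends the trivialization of $\nu(A)$. Let $B^+=B\times\{w_0\}$ be the corresponding parallel copy, and put $F^+=B^+\cap V_0$.

Cut two copies of $N$ along the product $B\times I$ that joins $B$ to $B^+$, and reglue them crosswise. We obtain a double cover
\[\pi\co X\to N\]
branched along $B\cup B^+$. It is trivial outside $\nu(B)$, so the rim torus $T\subset V_0$ has two lifts $T_1,T_2$.

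\begin{prop}\label{prop:X}
The manifold $X$ is symplectic, and $b_2^+(X)>1$. The tori $T_1,T_2$ are parallel, have square zero, and are nonzero in $H_2(X;\mathbb R)$.
\end{prop}

\begin{proof}
The preimage of $\nu(B)$ is the product of $B$ with an annulus. So $X$ consists of two copies of $N\setminus\nu^\circ(B)$, glued along $B\times S^1$ by the identity of $B$ and a reflection of $S^1$. This is a symplectic sum, so $X$ is symplectic \cite{Gompf,MW}. We have $\sigma(X)=2\sigma(N)=0$ and $\chi(X)=2\chi(N)-2\chi(B)\ge8$. Hence $2b_2^+(X)=b_2(X)\ge6$.

The tori $T_1$ and $T_2$ are pushoffs, to the two sides, of $\gamma\times S^1\subset B\times S^1$. Let $c\subset B\times S^1$ be a lift of $\gamma'$. Since $\gamma'$ lies in a ball, $c$ is homologous in each copy of $N\setminus\nu^\circ(B)$ to a multiple of the meridian of $B$. The meridian is rationally null-homologous there, because $[B]\ne0\in H_2(N;\mathbb Q)$. So $c$ bounds rational $2$--chains on both sides. Together they form a cycle whose intersection number with $\gamma\times S^1$ is $\pm1$.
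\end{proof}

\section{Constructing branched covers of $S^4$}\label{sect:Cover}

Call a branched cover $q\co N\to S^4$ \emph{admissible} if $N$ is closed and connected, the branch set is an embedded oriented surface $S$, and the monodromy of every meridian of $S$ has order two. Near a point of $S$ there are then coordinates $(x,y)\in\mathbb C^2$ in which $S=\{x=0\}$, and each local sheet is either a diffeomorphism or the map $(u,v)\mapsto(u^2,v)$. We orient $N$ by pulling back the orientation of $S^4$. A cover of degree $d$ is determined, with its total space up to diffeomorphism, by its monodromy $\pi_1(S^4\setminus S)\to\mathfrak S_d$.

This section is devoted to the following result. In it, $N$ and $X$ are arbitrary.

\begin{prop}\label{prop:Cover}
Let $q\co N\to S^4$ be admissible. Let $\pi\co X\to N$ be a connected double cover, branched along an embedded oriented surface $L$ with $[L]=0\in H_2(N;\mathbb R)$. Then there is an admissible cover $p\co X\to S^4$.

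Suppose also that $V_0\subset N$ is a ball whose boundary meets $L$ transversely in a nonempty link. Then we can choose $p$ and a ball $V\subset S^4$ so that
\begin{itemize}
\item[$(*)$] $p^{-1}(V)$ is the disjoint union of $\pi^{-1}(V_0)$ and of balls mapped diffeomorphically to $V$, and on $\pi^{-1}(V_0)$ the map $p$ is $\pi$ followed by a diffeomorphism $V_0\to V$.
\end{itemize}
\end{prop}

The composition $q\pi$ is a branched cover whose branch set has singular points. We first describe these points, and then remove them. Consider the following maps $\mathbb C^2\to\mathbb C^2$:
\[\alpha(u,v)=(u^2,v),\qquad\alpha'(u,v)=(u,v^2),\qquad\kappa(u,w)=(u^2,u+w^2).\]
Each is weighted homogeneous, and under each the preimage of the unit ball is a smooth $4$--ball.

\begin{defn}\label{defn:Sing}
A singular point of a branched cover of $S^4$ is \emph{standard} if, in some chart $(x,y)$ onto the unit ball centered at the point, the nontrivial local sheets and the branch set are given by one row of the following table.
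\begin{center}
\begin{tabular}{lll}
Type & Nontrivial sheets & Branch set\\\hline
$\mathrm I_k$ & one copy of $\kappa$, and $2k-2$ copies of $\alpha$ & $x(x-y^2)=0$\\
$\mathrm{II}_k$ & one copy of $\alpha'$, and $2k$ copies of $\alpha$ & $xy=0$\\
$\mathrm{III}$ & one copy of $\alpha$, and one copy of $\alpha'$ & $xy=0$
\end{tabular}
\end{center}
The branch set is required to carry its complex orientation. The point is \emph{positive} or \emph{negative} according as the chart preserves or reverses the orientation of $S^4$. A branched cover is \emph{balanced} if it is admissible apart from finitely many standard singular points, and each type has equally many positive and negative points.
\end{defn}

\begin{lem}\label{lem:Balanced}
In the setting of Proposition~\ref{prop:Cover}, we can move $L$ and $V_0$ by an ambient isotopy so that $q\pi$ is balanced, satisfies $(*)$, and has no singular point in $V$.
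\end{lem}

\begin{proof}
Let $S$ be the branch surface of $q$, and let $V$ be a ball disjoint from $S$. Isotope $V_0$, carrying $L$ along, onto a component of $q^{-1}(V)$. Then push $L$ off the other components. This gives $(*)$, and the remaining isotopies take place away from $q^{-1}(V)$.

Let $S_k\subset S$ consist of the components whose meridians act as products of $k$ disjoint transpositions. Write $q^{-1}(S_k)=R_k\sqcup R_k'$, where $q$ is ramified along $R_k$ and not along $R'_k$. These are closed surfaces, oriented by $S$. Make $L$ transverse to all of them, with the intersection points having distinct images in $S$.

At the image of an intersection point, take coordinates $(x,y)$ as in the definition of an admissible cover, with $S$ oriented by $y$. After conjugating $x$ if necessary, the chart preserves orientation exactly when the intersection point is positive. In the coordinates $(u,v)$ upstairs, $L$ is then locally a graph over the $u$--axis, oriented by $u$. By an isotopy through graphs, arrange that near the point
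\[L=\{v=u\}\ \text{ if it lies on }R_k,\qquad L=\{v=0\}\ \text{ if it lies on }R_k'.\]
In the first case $\pi$ is given by $w^2=v-u$, so $q\pi$ has a point of type $\mathrm I_k$. In the second case it has a point of type $\mathrm{II}_k$. The signed counts of these points are $L\cdot R_k$ and $L\cdot R_k'$, and both vanish because $[L]=0$.

Now $q|_L$ is an immersion, since near $R_k$ it is $u\mapsto(u^2,u)$. After a small perturbation away from $q^{-1}(S)$, its only multiple points are transverse double points, none of which lies on $S$. These are points of type III, and there are no further singular points.

To count them, consider the map induced by $dq$ from the normal bundle of $L$ to the normal bundle of the immersion $q|_L$. It is an orientation-preserving isomorphism away from the points of type I. Near such a point, trivialize the first bundle by $\partial_v$ and the second by the form $dx-2y\,dy$. The map becomes multiplication by $-2u$, so it has a zero whose index is the sign of the point. The normal Euler number of the immersion is therefore
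\[e=L\cdot L+\sum_kL\cdot R_k=0.\]
For an oriented surface immersed in $S^4$, the sum of $e$ and twice the signed number of double points is zero. So the signed count of points of type III vanishes too.
\end{proof}

We need two elementary modifications of a branched cover $f\co X\to Y$ of $4$--manifolds. Let $\beta\subset Y$ be a small flat $3$--ball away from the branch set. Cut two sheets along their copies of $\beta$ and reglue crosswise. This adds the sphere $\partial\beta$ to the branch set, with a transposition as monodromy. Over a small $4$--ball around $\beta$, two balls have been replaced with $S^3\times I$.

\begin{itemize}
\item If $Y=S^4$, one of the two sheets can be a new disjoint copy of $S^4$. The total space becomes $X\#S^4\cong X$ and the degree goes up by one. We call this \emph{adding a sheet}.
\item If both sheets belong to $X$, we call the operation a \emph{slit}. The new total space is the upper boundary of $X\times I$ with a $5$--dimensional $1$--handle attached. The belt sphere of the handle is the union of the two copies of $\beta$.
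\end{itemize}

\begin{lem}\label{lem:Cancel}
Let $f\co X\to S^4$ be a balanced cover which satisfies $(*)$, has no singular point in $V$, and has at least one singular point. Then $X$ admits a cover with the same properties and with two fewer singular points.
\end{lem}

\begin{proof}
Choose disjoint charts as in Definition~\ref{defn:Sing} around all the singular points, away from $V$. Let $W\subset S^4$ be the complement of $V$, the charts, and the branch set. Every component of the preimage of $V$ or of a chart has connected boundary. So $f^{-1}(W)$ is connected, and $\pi_1(W)$ acts transitively on the sheets.

Add a sheet, using a $3$--ball in $W$, and let $d$ be the new degree. A transitive subgroup of $\mathfrak S_{d-1}$, together with a transposition involving the new sheet, generates $\mathfrak S_d$. So, keeping the notation $f$ and $W$ for the new cover, the monodromy $\pi_1(W)\to\mathfrak S_d$ is onto. Moreover, there is now a trivial sheet over every chart.

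\medskip\noindent\emph{Step 1: gluing two singular points.}
Let $U,U'$ be the charts of a positive and a negative point of the same type. Let $\varphi\co U\to U'$ be given in coordinates by $(x,y)\mapsto(\bar x,\bar y)$. It reverses the orientations of both $S^4$ and the branch set. Since $\alpha,\alpha',\kappa$ have real coefficients, $\varphi$ lifts to a diffeomorphism $f^{-1}(U)\to f^{-1}(U')$.

Remove the interiors of $U,U'$ and glue the two boundary spheres by $\varphi$. Do the same upstairs using the lift. We get a branched cover
\[f'\co X'\to Y\cong S^1\times S^3.\]
Its branch set is still oriented, and the two singular points are gone. Suppose that $f^{-1}(U)$ consists of $r$ balls. Then $X'$ is the upper boundary of $X\times I$ with $r$ one-handles attached. Their belt spheres $Z_1,\dots,Z_r$ are the components of the preimage of the gluing sphere $Z\subset Y$. Number them so that $Z_1$ comes from a trivial sheet.

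\medskip\noindent\emph{Step 2: choosing a loop.}
Take a point $z\in Z$ off the branch set. Choose one point of its fiber on each $Z_i$ and call it $b_i$. Call the remaining points of the fiber $a_1,\dots,a_s$, so that $r+s=d$, and put $a_0=b_1$.

Since $\pi_1(W)\to\mathfrak S_d$ is onto, there is an embedded loop $\delta\subset Y$ with the following properties. It avoids $V$, the remaining charts, and the branch set. It meets $Z$ only at $z$, transversely. Its monodromy is the cycle
\[a_0\mapsto a_1\mapsto\dots\mapsto a_s\mapsto a_0,\]
fixing $b_2,\dots,b_r$. We refer to the lift of the path $\delta$ starting at a point $a$ of the fiber as \emph{track} $a$.

Choose small disjoint $3$--balls $\beta_1,\dots,\beta_s$, each crossing $\delta$ once, in this order. Make a slit at $\beta_j$ between the sheets that contain tracks $a_{j-1}$ and $a_j$. Let $Z'_j$ be the belt sphere of this slit, and let $X''\to Y$ be the resulting cover.

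In $X''$, the lift of $\delta$ starting at $a_0$ crosses every slit, finishes on track $a_s$, and so returns to $a_0$. For $j\ge1$, the lift starting at $a_j$ crosses only the $j$-th slit, finishes on track $a_{j-1}$, and so returns to $a_j$. The other lifts are unchanged. Thus every lift is closed. Write $\delta(a)$ for the lift through $a$.

\medskip\noindent\emph{Step 3: returning to $S^4$.}
Perform surgery on $\delta\subset Y$ and, with the lifted framings, on its $d$ lifts. Since $\delta$ meets $Z$ once, the new base is $S^4$. The new total space is the upper boundary of $X\times I$ with $d$ one-handles and $d$ two-handles attached. Pair the belt spheres with the attaching circles in the order
\[(Z_1,\delta(b_1)),\ \ (Z_1',\delta(a_1)),\dots,(Z_s',\delta(a_s)),\ \ (Z_2,\delta(b_2)),\dots,(Z_r,\delta(b_r)).\]
The sphere $Z_1$ meets only $\delta(b_1)$. The sphere $Z_j'$ meets only $\delta(b_1)$ and $\delta(a_j)$. For $i\geq2$, the sphere $Z_i$ meets only $\delta(b_i)$ and some of the $\delta(a_j)$. So each sphere meets its partner transversely in one point, and misses every circle that comes later in the list.

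The handles therefore cancel in the given order, and the total space is diffeomorphic to $X$. The cancellations take place away from the preimage of $V$, so $(*)$ persists. The branch set is oriented once we orient the new spheres arbitrarily. The remaining singular points keep their types and signs, so the new cover is balanced.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Cover}]
Start with the cover of Lemma~\ref{lem:Balanced}, and apply Lemma~\ref{lem:Cancel} until no singular point is left. If no ball $V_0$ is given, omit all mention of $V_0$ and $V$.
\end{proof}

\section{Proof of the main theorem}\label{sect:Proof}

We return to the manifolds $N=C\times C$ and $X$ of Section~\ref{sect:Sympl}.

\begin{lem}\label{lem:p}
There is an admissible cover $p\co X\to S^4$ which satisfies $(*)$ for the ball $V_0$ of Lemma~\ref{lem:B}.
\end{lem}

\begin{proof}
The double cover of $S^4$ branched along an unknotted torus is $S^2\times S^2$, and this cover is admissible. Consider the tower of double branched covers
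\[X\xrightarrow{\ \pi\ }C\times C\xrightarrow{\ \mathrm{id}\times\eta\ }C\times S^2\xrightarrow{\ \eta\times\mathrm{id}\ }S^2\times S^2.\]
Each branch surface consists of an even number of parallel copies of one surface. Orienting half of the copies each way makes it null-homologous. Now apply Proposition~\ref{prop:Cover} three times, keeping track of $V_0$ the last time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Let $d$ be the degree of $p$ and let $\Sigma\subset S^4$ be its branch surface. It is closed and orientable, and $(V,\Sigma\cap V)\cong(V,F\cup F^+)$ by $(*)$. For a knot $K$, let $\Sigma_K$ be obtained from $\Sigma$ by replacing $F\cup F^+$ with $F_K\cup F_K^+$. By Proposition~\ref{prop:Top}, every $\Sigma_K$ is topologically isotopic to $\Sigma$.

By (\ref{eq:rim}), the pair $(S^4,\Sigma_K)$ is obtained from $(S^4,\Sigma)$ by knot surgery on the rim torus $T$. The cover $p$ is trivial over $\nu(T)$. Performing the same surgery on all $d$ lifts of $T$ gives an admissible cover
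\[p_K\co X(K)\to S^4\]
of degree $d$, branched along $\Sigma_K$. By $(*)$, two of these lifts are $T_1$ and $T_2$. Each of the other lifts lies in a trivial sheet over $V$, inside a copy of $S^1\times D^3$. By (\ref{eq:rim}), surgery on it does not change that copy of $S^1\times D^3$ rel boundary. So $X(K)$ is obtained from $X$ by knot surgery on $T_1$ and $T_2$ alone.

Let $K_j$, for $j\geq 1$, be the twist knot with $\Delta_{K_j}=jt-(2j-1)+jt^{-1}$. Proposition~\ref{prop:X} and Corollary~\ref{cor:Large} give
\begin{equation}\label{eq:Growth}
b_2^+(X(K_j))>1\qquad\text{and}\qquad m(X(K_j))\ge j^2.
\end{equation}

For a closed orientable surface $S\subset S^4$, consider all admissible covers of degree $d$ branched along $S$, with both orientations on each total space. Let $M(S)$ be the maximum of $m$ over those with $b_2^+>1$, or zero if there are none. The group $\pi_1(S^4\setminus S)$ is finitely generated, so it has only finitely many homomorphisms to $\mathfrak S_d$. Hence $M(S)$ is finite. It depends only on the diffeomorphism type of the pair $(S^4,S)$.

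By (\ref{eq:Growth}) we have $M(\Sigma_{K_j})\ge j^2$. So there is a subsequence of the $\Sigma_{K_j}$ along which $M$ is strictly increasing. This subsequence is the required family.
\end{proof}

\begin{remark}\label{rem:conn}
Each use of Lemma~\ref{lem:Cancel} adds $2$--spheres to the branch surface, so $\Sigma$ is disconnected. Joining two components by a tube changes the cover, when the cover extends at all, by surgery on circles. In general this destroys the Seiberg--Witten invariant. The argument therefore gives no information about connected surfaces, and in particular none about $2$--knots.
\end{remark}

\end{document}
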